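\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[a4paper,body={160mm,230mm},centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf The critical H\"older exponent for strong solutions of kinetic and other degenerate SDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\bf Abstract}
We determine how regular a bounded drift $b$ must be for the degenerate equation $dX=AX\,dt+\sigma(b(t,X)\,dt+dW)$ to have a strong solution. If the noise needs $n\ge1$ integrations to spread through the system, pathwise uniqueness holds for all $\alpha$-H\"older drifts if and only if $\alpha\ge 2n/(2n+1)$. For the Langevin equation the critical exponent is $2/3$. Below the critical exponent we construct an explicit drift for which the solution, although unique in law, is not strong for any initial point. Hence the exponents known to be sufficient for kinetic equations, for chains of oscillators and for the stochastic wave equation cannot be lowered. At the critical exponent we prove uniqueness, with no continuity assumption in the directions of the noise. As an application we find the exact H\"older regularity of a running cost which guarantees an optimal control in the strong formulation.

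\section{Introduction}

Let $W$ be a $d$-dimensional Wiener process and let $b$ be a bounded Borel function. By the Girsanov theorem the Langevin equation
\begin{equation}\label{langevin}
dX_t=V_t\,dt,\qquad dV_t=b(t,X_t,V_t)\,dt+dW_t
\end{equation}
has a weak solution, which is unique in law. We ask when this solution is a function of $W$. More generally we consider
\begin{equation}\label{sde}
dX_t=AX_t\,dt+\sigma\big(b(t,X_t)\,dt+dW_t\big),\qquad X_0=x\in\R^N,
\end{equation}
where $A$ and $\sigma\neq0$ are arbitrary matrices. This is the form of the closed loop equation of a control problem in which the control acts through the noise.

When $\sigma$ is invertible, boundedness of $b$ is enough, by the theorem of Zvonkin \cite{Zv} and Veretennikov \cite{Ve80}. In the degenerate case the known results ask for regularity in the variables which the noise does not reach directly. Veretennikov \cite{Ve83} required smoothness in these variables. For (\ref{langevin}), Chaudru de Raynal \cite{CdR17} proved pathwise uniqueness when $b$ is H\"older continuous, with an exponent larger than $2/3$ in the position. The same number appears in the H\"older--Dini condition of Wang and Zhang \cite{WZ}, in the Sobolev conditions of \cite{FFPV} and \cite{Zh}, and in the work of Masiero and Priola \cite{MP} on the stochastic wave equation. For a chain of equations, Chaudru de Raynal, Honor\'e and Menozzi \cite{CHM} obtained uniqueness when the exponent exceeds
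$$\beta_j=\frac{2j}{2j+1}$$
in the variable which is separated from the noise by $j$ integrations. Several of these papers also allow multiplicative noise and nonlinear terms in the noiseless equations, which we do not consider.

To our knowledge it has remained open whether these thresholds belong to the equation or only to the method of proof, and even whether pathwise uniqueness can fail at all for (\ref{langevin}) with a bounded drift. The counterexamples of \cite{CdR18,CM} concern uniqueness in law, and their irregular drift acts on a noiseless component. They have no analogue for (\ref{sde}), where uniqueness in law always holds.

We answer both questions. Let $n$ be the smallest integer such that the ranges of $\sigma,A\sigma,\dots,A^n\sigma$ span a space invariant under $A$, and suppose $n\geq 1$. We prove that \emph{pathwise uniqueness holds in (\ref{sde}) for all bounded drifts which are $\alpha$-H\"older in $x$, uniformly in $t$, if and only if $\alpha\ge\beta_n$}. More precisely, the exponents $\beta_j$ themselves are sufficient, including $\beta_0=0$, which means mere measurability (Theorem \ref{thm-uniq}). If one of the exponents $\beta_j$, $j\ge1$, is lowered in a single coordinate, strong solutions may fail to exist, even when $b$ is Lipschitz in all the other coordinates (Theorem \ref{thm-non}).

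Our uniqueness proof has some resemblance to an argument used by Briand and Confortola \cite{BC} for quadratic backward stochastic differential equations (BSDEs). They compare two solutions by linearizing the difference of the equations and changing the probability. The coefficient produced by the linearization is not bounded, but it defines a martingale of bounded mean oscillation (BMO), and this can replace the Lipschitz condition. Here we work with the forward equation. After a Girsanov transform one of the two solutions is Gaussian, and the time integral of the difference of the drifts is described by a linear BSDE. At the critical exponents this integral satisfies an estimate of BMO type, proportional to the distance between the solutions. There is a logarithmic loss, but only in the noiseless directions, where it can be absorbed. Below the critical exponents we argue in the opposite direction: we prescribe the solution of the BSDE so that its martingale part is much larger than that distance, and read off the drift.

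Several ingredients come from earlier work. Lemma \ref{lem-davie} is a degenerate version of an estimate of Davie \cite{Da}, and its proof is a discrete form of the time reversal argument of Shaposhnikov \cite{Sh}. The dyadic expansion in the proof of Theorem \ref{thm-uniq} is that of the stochastic sewing lemma \cite{Le}, in a critical case as in \cite{Da,ABLM}. The use of infinitely many time intervals accumulating at $0$ goes back to Tsirelson \cite{Ts}. The closest counterexample is due to Hess-Childs and Rowan \cite{HR}. They show, for non-degenerate noise, that pathwise uniqueness can fail for distributional drifts, and they also consider fractional noise. As in their work, our two trajectories separate at the rate given by the central limit theorem. In our setting the drift is a continuous function, it may only act on the velocity, and the instability has to pass through the position.

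Section 2 fixes the notation. Section 3 proves uniqueness at the critical exponents and Section 4 contains the counterexample. In Section 5 we deduce consequences for equations in Hilbert spaces, and in Section 6 we turn to optimal control.

\section{Notations}

We fix $T>0$. The letters $C$ and $c$ denote positive constants which depend only on $A$, $\sigma$, $T$ and on the fixed data of each statement. We write $\E_s$ for the conditional expectation given $\calf_s$, $\|\cdot\|_2$ for the norm of $L^2(\Omega)$, $\partial_y$ for the derivative along a vector $y$, and $f_t=f(t,\cdot)$.

A solution of (\ref{sde}) is a continuous adapted process $X$ on a filtered probability space carrying an $(\calf_t)$-Wiener process $W$. It is strong if it is adapted to the completed filtration of $W$. For bounded Borel $b$, the Girsanov theorem shows that a solution exists and that the law of $(X,W)$ is unique. Therefore pathwise uniqueness is equivalent to the existence of a strong solution. One implication is the Yamada--Watanabe theorem. Conversely, if $X=F(W)$ for one solution, then the same identity holds for all of them.

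Let $\calk_j$ be the span of the ranges of $\sigma,\dots,A^j\sigma$, with $\calk_{-1}=\{0\}$. Let $E_j$ be the orthogonal complement of $\calk_{j-1}$ in $\calk_j$, and let $\Pi_j$ be the orthogonal projection on $E_j$. The integer $n$ of the introduction is the largest $j$ with $E_j\ne\{0\}$. We call it the index of $(A,\sigma)$. For (\ref{langevin}) we have $n=1$, $E_0$ is the space of velocities and $E_1$ that of positions. By definition,
\begin{equation}\label{order}
\zeta\in E_j\setminus\{0\}\quad\Longrightarrow\quad \sigma^*A^{*i}\zeta=0\ \text{ for } i<j,\qquad \sigma^*A^{*j}\zeta\ne0 .
\end{equation}
We set $\call f=\frac12{\rm Trace}(\sigma\sigma^*\nabla^2f)+\la Ax,\nabla f\ra$ and
$$U_t=\int_0^te^{(t-s)A}\sigma\,dW_s,\qquad R_tf(x)=\E f(x+U_t),\qquad P_tf(x)=R_tf(e^{tA}x).$$

The process $X_t-e^{tA}x$ takes its values in $\calk_n$. When $x$ is fixed we may thus replace $b(t,y)$ by $b(t,e^{tA}x+y)$ and suppose that
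\begin{equation}\label{kalman}
x=0,\qquad \calk_n=\R^N .
\end{equation}
We do so in the rest of this section and in the proofs of Section 3. Let $Q_t$ be the covariance of $U_t$, and let $|y|_t=\sum_jt^{-j}|\Pi_jy|$. The following estimates are classical, see \cite{Se}.

\begin{lem}\label{lem-scale}
For $0\le s\le t\le T$ and $t>0$ we have $|e^{sA}\sigma\xi|_t\le C|\xi|$ and $|Q_t^{-1/2}y|\le Ct^{-1/2}|y|_t$.
\end{lem}

\begin{proof}
We have $\Pi_je^{sA}\sigma=\frac{s^j}{j!}\Pi_jA^j\sigma+O(s^{j+1})$, which gives the first bound. Put $D_t=\sum_jt^j\Pi_j$ and $B(s)=\sum_j\frac{s^j}{j!}\Pi_jA^j\sigma$. As $t\to0$, the matrix $t^{-1}D_t^{-1}Q_tD_t^{-1}$ tends to $\int_0^1B(s)B(s)^*ds$, which is positive definite by (\ref{order}). Since $Q_t$ is nondecreasing, $Q_t\ge c\,tD_t^2$ on $(0,T]$.
\end{proof}

Differentiating the Gaussian density we obtain, for bounded Borel $f$,
\begin{equation}\label{gauss}
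\|\partial_yR_tf\|_\infty\le Ct^{-1/2}|y|_t\|f\|_\infty,\qquad \|\partial_z\partial_yR_tf\|_\infty\le Ct^{-1}|y|_t|z|_t\|f\|_\infty .
\end{equation}
In particular $\|\sigma^*\nabla P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$. If $f(r,x)$ is bounded and Borel, the linear BSDE
\begin{equation}\label{bsde}
Y_s=\int_s^tf(r,U_r)\,dr-\int_s^tZ_r\,dW_r,\qquad 0\le s\le t,
\end{equation}
is solved by
\begin{equation}\label{YZ}
Y_s=\int_s^tP_{r-s}f_r(U_s)\,dr,\qquad Z_s=\int_s^t\sigma^*\nabla P_{r-s}f_r(U_s)\,dr .
\end{equation}
To see this, apply It\^o's formula to the bounded martingale $s\mapsto P_{r-s}f_r(U_s)$ on $[0,r)$, and integrate in $r$ with the stochastic Fubini theorem.

\section{Uniqueness at the critical exponents}

In this section we work under the following assumption.

\begin{hyp}\label{hyp}
The function $b:[0,T]\times\R^N\to\R^d$ is bounded and Borel, and there is a constant $C$ such that, for all $t$, $x$ and $1\le j\le n$,
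$$|b(t,x+y)-b(t,x)|\le C|y|^{\beta_j},\qquad y\in E_j .$$
\end{hyp}

Nothing is required along $E_0$. The first lemma shows that, under this assumption, the noise smooths $b$ at the same rate in all directions.

\begin{lem}\label{lem-smooth}
For $0<t\le T$, $r\in[0,T]$ and $y,z\in\R^N$,
$$\|\partial_yR_tb_r\|_\infty\le Ct^{-1/2}|y|,\qquad \|\partial_z\partial_yR_tb_r\|_\infty\le Ct^{-1}|y|\,|z|_t .$$
\end{lem}

\begin{proof}
By linearity we may take $y\in E_j$. If $j=0$ this is (\ref{gauss}). If $j\ge1$, let $\tilde b$ be the mollification of $b_r$ along $E_j$ at the scale $t^{j+1/2}$. Since $(j+\frac12)\beta_j=j$, we have $\|b_r-\tilde b\|_\infty\le Ct^j$ and $\|\partial_y\tilde b\|_\infty\le Ct^{-1/2}|y|$. We apply (\ref{gauss}) to $b_r-\tilde b$, with $|y|_t=t^{-j}|y|$, and we use $\partial_yR_t\tilde b=R_t\partial_y\tilde b$ for the other part.
\end{proof}

\begin{lem}\label{lem-davie}
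If $f$ is bounded and Borel, $\xi\in\R^d$ and $t\le T$, then
$$\Big\|\int_0^t\big[f(r,U_r+\sigma\xi)-f(r,U_r)\big]dr\Big\|_2\le C\sqrt t\,|\xi|\,\|f\|_\infty .$$
\end{lem}

\begin{proof}
As $U_r$ has a density, we may suppose that $f$ is real and smooth with bounded derivatives, and that $\|f\|_\infty=|\xi|=1$. Applying the result to translates of $f$, we see that it is enough to bound $\int_0^t\partial_{\sigma\xi}f(r,U_r)\,dr$ by $C\sqrt t$ in $L^2$. Let $h=t/m$, $t_i=ih$, and put
$$F_i=f(t_i,U_{t_i}),\qquad \Delta_i=\la\xi,W_{t_i}-W_{t_{i-1}}\ra,\qquad v=\int_0^he^{uA}\sigma\xi\,du=h\sigma\xi+O(h^2).$$
The vector $v$ is the covariance of $U_{t_i}$ and $\Delta_i$. By Gaussian integration by parts, the variables $F_i\Delta_i-\partial_vf(t_i,U_{t_i})$ are martingale differences. Their norms are at most $\sqrt h+O(h)$, so
$$\Big\|\sum_{i=1}^mF_i\Delta_i-\int_0^t\partial_{\sigma\xi}f(r,U_r)\,dr\Big\|_2\le\sqrt t+o(1),\qquad m\to\infty .$$
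Let $\bar\Delta_i=\E[\Delta_i|U_{t_i}]=\la Q_{t_i}^{-1}v,U_{t_i}\ra$. The variable $\Delta_i-\bar\Delta_i$ is independent of the $\sigma$-field generated by $U_{t_i}$ and the increments of $W$ after $t_i$. Both $F_i$ and the variables $F_k(\Delta_k-\bar\Delta_k)$, $k>i$, are measurable for this $\sigma$-field. Hence the terms $F_i(\Delta_i-\bar\Delta_i)$ are orthogonal, and their sum has norm at most $\sqrt t$. Finally Lemma \ref{lem-scale} gives $\|\bar\Delta_i\|_2=|Q_{t_i}^{-1/2}v|\le Cht_i^{-1/2}$, so that $\|\sum_iF_i\bar\Delta_i\|_2\le C\sqrt t$.
\end{proof}

We can now prove the estimate of BMO type which replaces the Lipschitz condition. For $L\ge1$ we introduce the norm
$$[y]_L=|\Pi_0y|+L\,|y-\Pi_0y| .$$
Note that $|y|\le[y]_L\le2L|y|$, and that $[e^{uA}y]_L\le C[y]_L$ for $0\le u\le1/L$. For $\calf_s$-measurable vectors $y,y'$ we set
$$I_{s,t}(y,y')=\int_s^t\Big[b\big(r,U_r+e^{(r-s)A}y\big)-b\big(r,U_r+e^{(r-s)A}y'\big)\Big]dr .$$

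\begin{prop}\label{prop-bmo}
If $0\le t-s\le1/L$, then, with $C$ independent of $L$,
\begin{align}
|\E_sI_{s,t}(y,y')|&\le C\sqrt{t-s}\,|y-y'|,\label{mean}\\
\big(\E_s|I_{s,t}(y,y')|^2\big)^{1/2}&\le C\sqrt{t-s}\,\big([y-y']_L+e^{-L}\big).\label{bmo}
\end{align}
\end{prop}

\begin{proof}
Conditioning on $\calf_s$ and shifting time, we reduce to $s=0$ and to deterministic $y,y'$. Then (\ref{mean}) follows by integrating the first bound of Lemma \ref{lem-smooth}.

Let $z=y-y'$ and $c_r=e^{rA}y'+\Pi_0z$. We split the integrand as
$$\big[b(r,U_r+c_r)-b(r,U_r+e^{rA}y')\big]+f(r,U_r),\qquad f(r,x)=b(r,x+e^{rA}y)-b(r,x+c_r).$$
We can write $\Pi_0z=\sigma\xi$ with $|\xi|\le C|\Pi_0z|$. By Lemma \ref{lem-davie} the first bracket contributes at most $C\sqrt t\,|\Pi_0z|$.

For the second term we use the BSDE (\ref{bsde}) with generator $f$. We have
$$\mu:=\sup_{r\le t}|e^{rA}y-c_r|\le Ct|z|+|z-\Pi_0z|\le C[z]_L/L .$$
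Lemmas \ref{lem-scale} and \ref{lem-smooth}, together with (\ref{gauss}), give $\|P_uf_r\|_\infty\le C\mu u^{-1/2}$ and $\|\sigma^*\nabla P_uf_r\|_\infty\le C\min(\mu u^{-1},u^{-1/2})$. Thus $|Y_0|\le C\mu\sqrt t$ and, splitting the integral at $u=e^{-2L}$,
$$|Z_r|\le C\int_0^1\min(\mu u^{-1},u^{-1/2})\,du\le C(L\mu+e^{-L})\le C([z]_L+e^{-L}).$$
Since $\int_0^tf(r,U_r)dr=Y_0+\int_0^tZ_r\,dW_r$, this proves (\ref{bmo}).
\end{proof}

\begin{thm}\label{thm-uniq}
Under Assumption \ref{hyp}, for every $x\in\R^N$, pathwise uniqueness holds for (\ref{sde}) and the solution is strong.
\end{thm}

\begin{proof}
Let $X$ and $X'$ be two solutions driven by the same Wiener process.

(i) We first change the probability. Under a measure equivalent to $\P$, the process $W+\int_0^\cdot b(s,X_s)ds$ is a Wiener process. We work under this measure and denote the new Wiener process again by $W$, so that $X=U$. Put
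$$\delta=X'-X,\qquad \psi_t=\int_0^t\big[b(r,U_r+\delta_r)-b(r,U_r)\big]dr .$$
Both processes are bounded. Integrating by parts,
\begin{equation}\label{incr}
\delta_t-e^{(t-s)A}\delta_s=\int_s^te^{(t-r)A}\sigma\,d\psi_r=\sigma(\psi_t-\psi_s)+\int_s^te^{(t-r)A}A\sigma(\psi_r-\psi_s)\,dr .
\end{equation}
The remainder $D_{s,t}=\psi_t-\psi_s-I_{s,t}(\delta_s,0)$ satisfies
\begin{equation}\label{rem}
|D_{s,t}|\le C(t-s),\qquad |\E_sD_{s,t}|\le C(t-s)^{3/2}.
\end{equation}
The first bound is clear. For the second, let $\mathcal E$ be the stochastic exponential of $-\int_s^\cdot\dot\psi\,dW$ at time $r$. By the Girsanov theorem,
$$\E_s[\mathcal E\,b(r,X'_r)]=P_{r-s}b_r(X'_s)=\E_s\,b(r,U_r+e^{(r-s)A}\delta_s),$$
and $\E_s|\mathcal E-1|\le C\sqrt{r-s}$ because $\dot\psi$ is bounded.

(ii) Fix $L\ge1$ and $\ell=\kappa/L$, where $\kappa\in(0,1)$ will be chosen independently of $L$. Let $J=[a,a+\ell]\cap[0,T]$, and set
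$$\rho=\sup_{t\in J}\|[\delta_t]_L\|_2,\qquad \phi(h)=\sup\{\|\psi_t-\psi_s\|_2:\ s,t\in J,\ |t-s|\le h\}.$$
Since $\sigma$ takes values in $E_0$ and $L\ell\le1$, (\ref{incr}) gives
\begin{equation}\label{incr2}
\big\|[\delta_t-e^{(t-s)A}\delta_s]_L\big\|_2\le C\phi(h),\qquad s,t\in J,\quad 0\le t-s\le h .
\end{equation}
Let $M=\lceil3L\rceil$, $h_m=2^{-m}\ell$ and $\phi_m=\phi(h_m)/\sqrt{h_m}$. Note that $\sqrt{h_M}\le e^{-L}$.

Take $0\le m\le M$ and $[s,t]\subset J$ with $t-s\le h_m$. For $0\le i\le M-m$, let $S_i$ be the sum of $I_{u,u'}(\delta_u,0)$ over the $2^i$ equal subintervals $[u,u']$ of $[s,t]$. By (\ref{bmo}),
$$\|S_0\|_2\le C\sqrt{h_m}\,(\rho+e^{-L}).$$
The difference $S_i-S_{i-1}$ is a sum of $2^{i-1}$ terms $I_{u,u'}(\delta_u,e^{(u-u'')A}\delta_{u''})$, where $u''<u<u'$ are consecutive points of the $i$-th partition and the intervals $[u,u']$ are disjoint. We write each term as its conditional expectation given $\calf_u$ plus a martingale difference. From (\ref{mean}), (\ref{bmo}) and (\ref{incr2}) we get
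\begin{align*}
\|S_i-S_{i-1}\|_2&\le C2^i\sqrt{h_{m+i}}\,\phi(h_{m+i})+C2^{i/2}\sqrt{h_{m+i}}\,\big(\phi(h_{m+i})+e^{-L}\big)\\
&\le Ch_m\phi_{m+i}+C\sqrt{h_m}\,e^{-L}.
\end{align*}
The same decomposition and (\ref{rem}) give
$$\|\psi_t-\psi_s-S_{M-m}\|_2\le C\sqrt{h_mh_M}\le C\sqrt{h_m}\,e^{-L}.$$
Adding these estimates, and writing $\Sigma=\sum_{i=0}^M\phi_i$, we arrive at
\begin{equation}\label{phim}
\phi_m\le C(\rho+Le^{-L})+C\sqrt{h_m}\,\Sigma,\qquad 0\le m\le M .
\end{equation}

(iii) Summing (\ref{phim}) over $m$ gives $\Sigma\le CL(\rho+Le^{-L})+C\sqrt\kappa\,\Sigma$. For small $\kappa$ the last term is absorbed. Then (\ref{phim}) with $m=0$ yields
$$\phi(\ell)\le C(\sqrt\ell+L\ell)(\rho+Le^{-L})\le C\sqrt\kappa\,(\rho+Le^{-L}).$$
On the other hand $\rho\le C\|[\delta_a]_L\|_2+C\phi(\ell)$ by (\ref{incr2}). We can therefore fix $\kappa$ and $C_0\ge1$, independent of $L$ and $a$, such that
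$$\sup_{t\in J}\|[\delta_t]_L\|_2\le C_0\big(\|[\delta_a]_L\|_2+Le^{-L}\big).$$

(iv) Suppose that $\delta_a=0$. Iterating the last inequality on consecutive intervals of length $\kappa/L$, we obtain
$$\|\delta_t\|_2\le(2C_0)^{1+(t-a)L/\kappa}\,Le^{-L},\qquad t\ge a .$$
Letting $L\to\infty$ shows that $\delta_t=0$ for $0\le t-a<\kappa/\log(2C_0)$. Since $\delta_0=0$, finitely many steps give $X=X'$ on $[0,T]$.
\end{proof}

\section{Non-uniqueness below the critical exponents}

We no longer assume (\ref{kalman}). The main result of this section is the following.

\begin{thm}\label{thm-non}
Let $1\le j\le n$, let $\zeta$ be a unit vector of $E_j$ and let $0<\alpha<\beta_j$. There is a continuous function $b:[0,T]\times\R^N\to\R^d$, smooth for $t>0$, such that
\begin{equation}\label{regb}
|b|\le1,\qquad |b(t,x+y)-b(t,x)|\le|\la\zeta,y\ra|^\alpha+|y| ,
\end{equation}
and with the following property. For every $x\in\R^N$ there are two solutions $X,X'$ of (\ref{sde}), with the same filtration and the same Wiener process, such that almost surely $X_{2^{-k}}\ne X'_{2^{-k}}$ for all large $k$. In particular (\ref{sde}) has no strong solution, for any initial point and on any interval $[0,T']$.
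\end{thm}

The drift acts during short periods starting at the times $2^{-k}$. Each period turns a small gap in the coordinate $\la\zeta,x\ra$ into a much larger, nearly Gaussian gap in the direction of the noise. The linear flow then carries this gap back to the coordinate $\la\zeta,x\ra$ before the next period begins.

\subsection{Construction of the drift}

Let $q(s)=\sigma^*e^{sA^*}\zeta$. By (\ref{order}) there are $c_0>0$ and a unit vector $\mathbf e\in\R^d$ such that
\begin{equation}\label{q}
q(s)=c_0s^j\mathbf e+O(|s|^{j+1}),\qquad q'(s)=O(|s|^{j-1}),\qquad s\to0 .
\end{equation}
Fix $\theta\in(0,\frac14]$ such that $j-\theta>\alpha(j+\frac12)$, and define $\varrho>1$ by $1/\varrho=1-3\theta/(8j+4)$. We set
$$t_k=2^{-k},\qquad h_k=\exp(-\varrho^k),\qquad r_k=h_k^{j+1/2},\qquad \nu_k=\lceil h_k^{\theta-1}\rceil,\qquad \tau_k=\nu_kh_k .$$
When $k$ is fixed we omit it from $h,r,\nu,\tau$, and we also write
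$$a=h^{j-\theta},\qquad \varepsilon=a\sqrt h=rh^{-\theta},\qquad w=\varepsilon\sqrt\tau .$$
We have $h^\theta\le\tau\le2h^\theta$ and $r_{k-1}=rh^{-3\theta/8}$. Consequently
\begin{equation}\label{param}
rh^{-\theta/2}\le w\le2rh^{-\theta/2},\qquad h^{-\theta/8}\le\frac w{r_{k-1}}\le2h^{-\theta/8},\qquad h_{k-1}\le h^{3/4}.
\end{equation}
Observe that every positive power of $h_k$ tends to $0$ faster than every power of $2^{-k}$. We only use indices $k\ge k_0$, where $k_0$ is large; in particular $\tau_k<t_k$ and $t_{k_0-1}\le T$. No constant below depends on $k$ or $k_0$.

Fix a nonzero real function $\eta\in C_c^\infty(0,1)$ and put
$$p(s)=h^{-j}q(-hs)=c_0(-s)^j\mathbf e+O(h),\qquad \chi(s)=\eta'(s)-\tfrac12\eta(s)|p(s)|^2,\qquad s\in[0,1].$$
On the support of $\eta$ the function $|p|$ is bounded away from $0$, and $(-1)^jp/|p|=\mathbf e+O(h)$.

We divide the period $[t_k,t_k+\tau]$ into $\nu$ slots $[s_i,s_{i+1})$, where $s_i=t_k+ih$. For $t$ in the $i$-th slot, and with $s=(t-s_i)/h$, we define
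$$\Theta(t,x)=\frac1r\la\zeta,e^{(s_i-t)A}x\ra,\qquad \varphi(t,x)=\varepsilon\sqrt h\,\eta(s)\sin\Theta(t,x).$$
The phase satisfies $\partial_t\Theta+\la Ax,\nabla\Theta\ra=0$ and $\sigma^*\nabla\Theta=h^{-1/2}p(s)$. Hence
\begin{equation}\label{fz}
f:=-(\partial_t+\call)\varphi=-a\chi(s)\sin\Theta,\qquad z:=\sigma^*\nabla\varphi=\varepsilon\,\eta(s)p(s)\cos\Theta .
\end{equation}
In other words, along the linear process the pair $(\varphi,z)$ solves the BSDE with generator $f$ and terminal value $0$. The drift is
\begin{equation}\label{defb}
b(t,x)=(-1)^jf(t,x)\frac{p(s)}{|p(s)|}=f(t,x)\,\mathbf e+O(ah).
\end{equation}
Outside the periods $[t_k,t_k+\tau_k]$, $k\ge k_0$, we set $b=0$. For (\ref{langevin}) with $d=1$, the drift in a slot is simply
$$b(t,x,v)=-h^{1-\theta}\chi\Big(\frac{t-s_i}h\Big)\sin\frac{x-(t-s_i)v}{h^{3/2}} .$$

The function $b$ is smooth for $t>0$. It is continuous at $t=0$, since $|b|\le Ca$ in the $k$-th period. Moreover $\nabla\Theta=(\zeta+O(h))/r$, so that
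$$|b(t,x+y)-b(t,x)|\le Ca\min\Big(1,\frac{|\la\zeta,y\ra|+h|y|}r\Big)\le Car^{-\alpha}|\la\zeta,y\ra|^\alpha+Ch^{1/2-\theta}|y| .$$
By the choice of $\theta$, $ar^{-\alpha}$ is a positive power of $h$. Thus (\ref{regb}) holds if $k_0$ is large.

\subsection{Amplification of the difference}

Consider the closed sets
$$G_k=\Big\{y\in\R^N:\ |y|\le r_kh_k^{-\theta/2},\ \Big|\sin\frac{\la\zeta,y\ra}{2r_k}\Big|\ge2^{-k}\Big\}.$$

\begin{lem}\label{lem-amp}
Let $k\ge k_0$, and let $X,X'$ solve the equation on $[t_k,t_{k-1}]$, with the same $W$ and with deterministic values at time $t_k$. Put $\delta=X-X'$. If $\delta_{t_k}\in G_k$, then $\P(\delta_{t_{k-1}}\notin G_{k-1})\le C2^{-k}$.
\end{lem}

\begin{proof}
Let $\Phi=\la\zeta,\delta_{t_k}\ra/r$ and $\bar t=t_k+\tau$. For $t\in[t_k,t_{k-1}]$ we set
$$\psi_t=\int_{t_k}^t\big[b(u,X_u)-b(u,X'_u)\big]du,\qquad \psi^*=\sup_t|\psi_t| .$$
The process $\psi$ is constant after $\bar t$, and
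\begin{equation}\label{duh}
\delta_t=e^{(t-t_k)A}\delta_{t_k}+\int_{t_k}^te^{(t-u)A}\sigma\,d\psi_u .
\end{equation}

(i) We show that $\psi$ is close to a martingale. By It\^o's formula and (\ref{fz}), on $[t_k,\bar t\,]$,
$$f(t,X_t)\,dt=-d\varphi(t,X_t)+\la z,b\ra(t,X_t)\,dt+\la z(t,X_t),dW_t\ra ,$$
and the same holds for $X'$. Let $M_t=\int_{t_k}^t\la z(u,X_u)-z(u,X'_u),dW_u\ra$. Using (\ref{defb}) and $\theta\le\frac14$, we find
\begin{equation}\label{psiM}
\sup_{t\le\bar t}|\psi_t-M_t\mathbf e|\le C(\varepsilon\sqrt h+\varepsilon a\tau+ah\tau)\le Cw\big(\sqrt{h/\tau}+a\sqrt\tau\big)\le Cwh^\theta .
\end{equation}
Since $\la M\ra_{\bar t}\le Cw^2$, Doob's inequality gives $\E\psi^*\le Cw$.

(ii) The difference of the phases stays close to $\Phi$. Write $\Theta_t=\Theta(t,X_t)$ and $\Theta'_t=\Theta(t,X'_t)$. For $t$ in the $i$-th slot, (\ref{duh}) gives
$$\Theta_t-\Theta'_t=\frac1r\la\zeta,e^{(s_i-t_k)A}\delta_{t_k}\ra+\frac1r\int_{t_k}^t\la q(s_i-u),d\psi_u\ra .$$
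Here $|s_i-u|\le\tau$. We integrate by parts and use (\ref{q}), (\ref{param}) and $\delta_{t_k}\in G_k$ to obtain
\begin{equation}\label{phase}
\E\sup_{t<\bar t}|\Theta_t-\Theta'_t-\Phi|\le C\frac{\tau|\delta_{t_k}|+\tau^j\,\E\psi^*}r\le Ch^{\theta/2}.
\end{equation}

(iii) Next we compute the bracket of $M$. Let $\omega(t)=\eta(s)^2|p(s)|^2$, with $s=(t-s_i)/h$ in the $i$-th slot. Let $\bar\omega$ be the mean of $\omega$ over a slot; it satisfies $c\le\bar\omega\le C$. By (\ref{fz}),
$$S:=\frac{\la M\ra_{\bar t}}{w^2}=\frac1\tau\int_{t_k}^{\bar t}\omega(t)(\cos\Theta_t-\cos\Theta'_t)^2dt .$$
We have $(\cos\Theta-\cos(\Theta-\Phi))^2=2\sin^2(\Phi/2)\,(1-\cos(2\Theta-\Phi))$. Thus (\ref{phase}) implies
$$\E|S-S_0|\le Ch^{\theta/2}+2\,\E|\Lambda|,$$
where
$$S_0=2\bar\omega\sin^2\frac\Phi2,\qquad \Lambda=\frac1\nu\sum_{i=0}^{\nu-1}\Lambda_i,\qquad \Lambda_i=\frac1h\int_{s_i}^{s_{i+1}}\omega(t)e^{2\mathrm i\Theta_t}dt .$$

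The variable $\Lambda$ involves only one of the two solutions, so we can estimate it by a Girsanov transform. Let $\Q$ be the probability under which $W-W_{t_k}+\int_{t_k}^\cdot b(u,X_u)du$ is a Wiener process on $[t_k,\bar t\,]$. Then $\E^\Q(d\P/d\Q)^2\le e^{Ca^2\tau}\le C$. Take $l<i$ and $t$ in the $i$-th slot. Under $\Q$, and conditionally on $\calf_{s_{l+1}}$, the variable $\Theta_t$ is Gaussian with variance
$$\frac1{r^2}\int_{s_{l+1}}^t|q(s_i-u)|^2du\ge\frac1{r^2}\int_0^{(i-l-1)h}|q(u)|^2du\ge c\,(i-l-1)^{2j+1}.$$
The variable $\Lambda_l$ is bounded and $\calf_{s_{l+1}}$-measurable, so $|\E^\Q\Lambda_i\overline{\Lambda_l}|\le Ce^{-c(i-l)}$. It follows that $\E^\Q|\Lambda|^2\le C/\nu$. By the Cauchy--Schwarz inequality $\E|\Lambda|\le C\nu^{-1/2}\le Ch^{\theta/2}$, and therefore
\begin{equation}\label{bracket}
\E|S-S_0|\le Ch^{\theta/2}.
\end{equation}

(iv) We deduce that $\psi_{\bar t}$ is almost Gaussian. By the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY}, on an extension of the probability space we have $M_{\bar t}=wB_S$, where $B$ is a real Brownian motion in a filtration for which $S$ is a stopping time. As $S$ is bounded and $S_0$ is deterministic, $\E|B_S-B_{S_0}|^2=\E|S-S_0|$. Combining (\ref{psiM}) and (\ref{bracket}),
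\begin{equation}\label{kick}
\E|\psi_{\bar t}-wB_{S_0}\mathbf e|\le Cwh^{\theta/4}.
\end{equation}

(v) It remains to follow the difference up to the time $t_{k-1}=2t_k$. Let $\Phi'=\la\zeta,\delta_{t_{k-1}}\ra/r_{k-1}$. By (\ref{duh}) and an integration by parts,
$$r_{k-1}\Phi'=\la\zeta,e^{t_kA}\delta_{t_k}\ra+\int_{t_k}^{\bar t}\la q(t_{k-1}-u),d\psi_u\ra=\la\zeta,e^{t_kA}\delta_{t_k}\ra+\la q(t_k),\psi_{\bar t}\ra+O(\tau\psi^*).$$
In view of (\ref{kick}) and (\ref{param}) we can write
$$\Phi'=\Phi_0+\lambda B_{S_0}+R,\qquad \lambda=\frac{w\,\la q(t_k),\mathbf e\ra}{r_{k-1}}\ge c\,2^{-jk}h^{-\theta/8},\qquad \E|R|\le Ch^{\theta/8},$$
where $\Phi_0$ is deterministic. Since $\delta_{t_k}\in G_k$, we have $\sqrt{S_0}\ge c2^{-k}$. Hence the Gaussian variable $\Phi_0+\lambda B_{S_0}$ has variance at least $1$ if $k_0$ is large, and its law modulo $2\pi$ has a density bounded by a universal constant. This gives
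$$\P\Big(\Big|\sin\frac{\Phi'}2\Big|<2^{-(k-1)}\Big)\le\P\Big(\Big|\sin\frac{\Phi_0+\lambda B_{S_0}}2\Big|<3\cdot2^{-k}\Big)+\P(|R|>2^{-k})\le C2^{-k}.$$
Finally (\ref{duh}) yields $\E|\delta_{t_{k-1}}|\le C(|\delta_{t_k}|+\E\psi^*)\le Cw$. By Markov's inequality and (\ref{param}),
$$\P\big(|\delta_{t_{k-1}}|>r_{k-1}h_{k-1}^{-\theta/2}\big)\le Ch^{-\theta/8}h^{3\theta/8}\le C2^{-k}. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-non}]
For $m\ge k_0$ the drift $b^m=b\,\mathbf 1_{t\ge t_m}$ is Lipschitz in $x$. Let $X^m$ and $X'^m$ be the strong solutions with drift $b^m$ and the same $W$, starting from $x$ and from $x-\pi r_me^{-t_mA}\zeta$. Their difference at time $t_m$ is $\pi r_m\zeta$, which belongs to $G_m$. By Lemma \ref{lem-amp} and the Markov property of the pair,
\begin{equation}\label{final}
\P\big(X^m_{t_k}-X'^m_{t_k}\notin G_k\big)\le C2^{-k},\qquad k_0\le k\le m .
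\end{equation}
The drifts are uniformly bounded, so the laws of $(X^m,X'^m,W)$ are tight on the space of continuous paths. Let $(X,X',W)$ be a limit in law along a subsequence. The increments of $W$ after time $t$ are independent of the past of the triple, because this property is preserved by weak limits. Since $b$ is bounded and continuous and $b^m\to b$ uniformly, both $X$ and $X'$ solve (\ref{sde}) with initial point $x$.

The sets $G_k$ are closed, so (\ref{final}) holds for $X-X'$ and every $k\ge k_0$. As $0\notin G_k$, the Borel--Cantelli lemma concludes the proof.
\end{proof}

Theorem \ref{thm-uniq}, and Theorem \ref{thm-non} with $j=n$, give the statement announced in the introduction.

\begin{cor}
Let $n\ge1$ and $\alpha\in(0,1]$. Pathwise uniqueness holds in (\ref{sde}) for every bounded Borel drift which is $\alpha$-H\"older in $x$, uniformly in $t$, if and only if $\alpha\ge2n/(2n+1)$. For arbitrary $(A,\sigma)$, it holds for every bounded Borel drift if and only if the range of $\sigma$ is invariant under $A$.
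\end{cor}

\begin{rem}
Our drift depends on time, as is allowed in \cite{CdR17,WZ,CHM,MP}. We do not determine the threshold for the smaller classes of autonomous drifts, or of drifts in (\ref{langevin}) which do not depend on the velocity.
\end{rem}

\section{Equations in Hilbert spaces}

Let $H$ and $\Xi$ be separable Hilbert spaces, and let $W$ be a cylindrical Wiener process in $\Xi$. Let $A$ generate a strongly continuous semigroup on $H$, and let $\sigma:\Xi\to H$ be a bounded operator such that the Hilbert--Schmidt norm of $e^{tA}\sigma$ is square integrable on $[0,T]$. We consider
\begin{equation}\label{mild}
X_t=e^{tA}x+\int_0^te^{(t-s)A}\sigma\big(B(s,X_s)\,ds+dW_s\big).
\end{equation}
Let $H_0\subset D(A^*)$ be a finite dimensional space invariant under $A^*$, and let $\Pi$ be the orthogonal projection on $H_0$. We set $A_0=(A^*|_{H_0})^*$, $\Xi_0=\sigma^*H_0$ and $\sigma_0=\Pi\sigma|_{\Xi_0}$.

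\begin{cor}
Suppose that $(A_0,\sigma_0)$ has index $n\ge1$, and let $0<\alpha<\beta_n$. There is a bounded continuous map $B:[0,T]\times H\to\Xi$, $\alpha$-H\"older in $x$ uniformly in $t$, such that for every $x\in H$ pathwise uniqueness fails for (\ref{mild}) and there is no strong solution.
\end{cor}

\begin{proof}
Let $b$ be given by Theorem \ref{thm-non} for $(A_0,\sigma_0)$, and put $B(t,x)=b(t,\Pi x)$. Take two different solutions $\xi,\xi'$ in $H_0$ starting from $\Pi x$. Complete their Wiener process by an independent cylindrical Wiener process in $\Xi_0^\perp$. Define $X$ by the right-hand side of (\ref{mild}) with $b(s,\xi_s)$ in place of $B(s,X_s)$, and define $X'$ likewise.

We have $\Pi e^{tA}=e^{tA_0}\Pi$, and $\Pi\sigma$ vanishes on $\Xi_0^\perp$. Hence $\Pi X=\xi$ and $\Pi X'=\xi'$, so $X$ and $X'$ are different solutions of (\ref{mild}). The law of $(X,W)$ is unique by the Girsanov theorem, and therefore no solution is strong.
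\end{proof}

For the wave equation on $(0,\pi)$ with Dirichlet conditions and space-time white noise, we have $H=L^2\times H^{-1}$, $\Xi=L^2$, $A(y_1,y_2)=(y_2,\Delta y_1)$ and $\sigma\xi=(0,\xi)$. The first Fourier mode provides a space $H_0$ with index $1$. So the exponent $2/3$ of \cite{MP} cannot be lowered.

As a second example, take the Dirichlet Laplacian on $L^2(0,\pi)$ and a scalar noise, $\sigma\xi=\xi\,y_0$, where $y_0$ has infinitely many nonzero sine coefficients. By the Vandermonde determinant, any $n+1$ of the corresponding modes span a space with index $n$. For this heat equation no H\"older exponent $\alpha<1$ is sufficient.

\section{Application to optimal control}

We return to finite dimension and suppose that $n\ge1$. We consider the state equation and the cost
\begin{gather*}
dX^u_t=AX^u_t\,dt+\sigma(u_t\,dt+dW_t),\qquad X^u_0=x,\\
J(u)=\E\int_0^T\Big(\frac12|u_t|^2+g(t,X^u_t)\Big)dt ,
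\end{gather*}
where $g$ is bounded and Borel and the control is progressively measurable with $\E\int_0^T|u_t|^2dt<\infty$. Problems of this kind lead to quadratic BSDEs. In \cite{FHT} and \cite{BC} their closed loop equation is solved in the weak sense, so that the probability space is part of the optimal control. We call a control \emph{strong} if it is adapted to the completed filtration of $W$. The next theorem says exactly when H\"older regularity of the cost makes the weak formulation unnecessary. Put
$$\gamma_n=\frac{2n-1}{2n+1},$$
so that $\gamma_n=1/3$ for the Langevin system.

\begin{thm}\label{thm-control}
\begin{description}
\item[(i)] If $g$ is $\gamma_n$-H\"older in $x$, uniformly in $t$, then for every $x$ there is a strong optimal control.
\item[(ii)] If $0<\gamma<\gamma_n$, there is a bounded continuous $g$, $\gamma$-H\"older in $x$ uniformly in $t$, with the following property. For every $x$, the infimum of $J$ over strong controls is not attained, although it equals the minimum in the weak formulation.
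\end{description}
\end{thm}

\begin{proof}
In both cases we shall find a bounded feedback $b$ and a number $Y_0$ for which the fundamental relation
\begin{equation}\label{fund}
J(u)=Y_0+\frac12\E\int_0^T|u_t-b(t,X^u_t)|^2dt
\end{equation}
holds for every control.

(i) We may assume (\ref{kalman}). Write $\gamma=\gamma_n$ and let
$$\Psi(t,y)=\E\exp\Big(-\int_t^Tg\big(s,e^{(s-t)A}y+U_{s-t}\big)ds\Big).$$
This function is bounded above, bounded away from $0$, and $\gamma$-H\"older in $y$. By the Markov property,
\begin{equation}\label{FK}
\Psi_t=1-\int_t^TP_{s-t}(g_s\Psi_s)\,ds .
\end{equation}
Let $f$ be bounded and $\gamma$-H\"older. We mollify $f$ in all the variables at the scale $t^{n+1/2}$ and argue as in Lemma \ref{lem-smooth}. Since $(n+\frac12)(1-\gamma)=1$, we get $\|\nabla P_tf\|_\infty\le Ct^{-1}$ and $\|\nabla\sigma^*\nabla P_tf\|_\infty\le Ct^{-3/2}$. We can also apply (\ref{gauss}) to the difference of two translates of $f$. Thus the increments of both $P_tf$ and $\sigma^*\nabla P_tf$ along a vector $y$ are bounded by
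$$C\min\big(t^{-1/2}|y|^\gamma,\ t^{-3/2}|y|\big).$$
The integral of this bound in $t$ is at most $C|y|^{(1+\gamma)/2}=C|y|^{\beta_n}$. By (\ref{FK}), the feedback $b=\sigma^*\nabla\Psi/\Psi$ is bounded and $\beta_n$-H\"older, so it satisfies Assumption \ref{hyp}.

By (\ref{bsde}), (\ref{YZ}) and (\ref{FK}), $d\Psi(t,U_t)=\Psi(t,U_t)\big(g(t,U_t)dt+\la b(t,U_t),dW_t\ra\big)$. Hence $Y_t=-\log\Psi(t,U_t)$ solves the quadratic BSDE
$$dY_t=\Big(\frac12|b|^2-g\Big)(t,U_t)\,dt-\la b(t,U_t),dW_t\ra,\qquad Y_T=0 .$$
Given a control $u$, we stop it when $\int_0^t|u_s|^2ds$ reaches $m$, apply the Girsanov theorem, and let $m\to\infty$. This shows that the same equation holds with $X^u$ in place of $U$ and $u_tdt+dW_t$ in place of $dW_t$. Taking expectations gives (\ref{fund}). By Theorem \ref{thm-uniq} the closed loop equation (\ref{sde}) has a strong solution $X$, and $u_t=b(t,X_t)$ is optimal.

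(ii) We use the drift of Section 4 with $j=n$, choosing $\theta$ so small that also $n-\frac12-\theta>\gamma(n+\frac12)$. In each slot put
$$v(t,x)=(-1)^{n+1}a\sqrt h\,\frac{\chi(s)}{|p(s)|}\cos\Theta(t,x),$$
and put $v=0$ outside the periods. By (\ref{fz}) and (\ref{defb}) we have $b=-\sigma^*\nabla v$. We define $g$ through the Hamilton--Jacobi--Bellman equation
$$\partial_tv+\call v-\tfrac12|\sigma^*\nabla v|^2+g=0,\qquad t>0,$$
and we set $g(0,\cdot)=0$. The computation which led to (\ref{fz}) shows that $|g|\le Cah^{-1/2}$ and $|\nabla g|\le Cah^{-1/2}/r$ in the $k$-th period. Since $ah^{-1/2}r^{-\gamma}$ is a positive power of $h$, the function $g$ is bounded, continuous and $\gamma$-H\"older in $x$.

We have $v(T,\cdot)=0$, and $v(t,\cdot)\to0$ uniformly as $t\to0$. It\^o's formula on $[t,T]$ therefore gives, in the limit, (\ref{fund}) with $Y_0=0$. A weak solution of (\ref{sde}) provides a control with zero cost. The strong controls $u_t=b^m(t,X^m_t)$, with $b^m$ and $X^m$ as in the proof of Theorem \ref{thm-non}, have cost at most $t_m/2$. So the infimum over strong controls is $0$. If a strong control attained it, its trajectory would be a strong solution of (\ref{sde}), which contradicts Theorem \ref{thm-non}.
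\end{proof}

\begin{thebibliography}{99}

\bibitem{ABLM} S. Athreya, O. Butkovsky, K. L\^e, L. Mytnik. Well-posedness of stochastic heat equation with distributional drift and skew stochastic heat equation. {\em Comm. Pure Appl. Math.} {\bf 77} (2024).

\bibitem{BC} Ph. Briand, F. Confortola. Quadratic BSDEs with random terminal time and elliptic PDEs in infinite dimension. {\em Electron. J. Probab.} {\bf 13} (2008).

\bibitem{CdR17} P.-E. Chaudru de Raynal. Strong existence and uniqueness for degenerate SDE with H\"older drift. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 53} (2017), 259--286.

\bibitem{CdR18} P.-E. Chaudru de Raynal. Weak regularization by stochastic drift: result and counter example. {\em Discrete Contin. Dyn. Syst.} {\bf 38} (2018), 1269--1291.

\bibitem{CHM} P.-E. Chaudru de Raynal, I. Honor\'e, S. Menozzi. Strong regularization by Brownian noise propagating through a weak H\"ormander structure. {\em Probab. Theory Related Fields} {\bf 184} (2022), 1--83.

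\bibitem{CM} P.-E. Chaudru de Raynal, S. Menozzi. Regularization effects of a noise propagating through a chain of differential equations: an almost sharp result. {\em Trans. Amer. Math. Soc.} {\bf 375} (2022), 1--45.

\bibitem{Da} A. M. Davie. Uniqueness of solutions of stochastic differential equations. {\em Int. Math. Res. Not.} (2007), Art. ID rnm124.

\bibitem{FFPV} E. Fedrizzi, F. Flandoli, E. Priola, J. Vovelle. Regularity of stochastic kinetic equations. {\em Electron. J. Probab.} {\bf 22} (2017).

\bibitem{FHT} M. Fuhrman, Y. Hu, G. Tessitore. On a class of stochastic optimal control problems related to BSDEs with quadratic growth. {\em SIAM J. Control Optim.} {\bf 45} (2006), 1279--1296.

\bibitem{HR} E. Hess-Childs, K. Rowan. Sharp pathwise nonuniqueness for additive SDEs. Preprint, arXiv:2604.23883 (2026).

\bibitem{Le} K. L\^e. A stochastic sewing lemma and applications. {\em Electron. J. Probab.} {\bf 25} (2020).

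\bibitem{MP} F. Masiero, E. Priola. Well-posedness of semilinear stochastic wave equations with H\"older continuous coefficients. {\em J. Differential Equations} {\bf 263} (2017), 1773--1812.

\bibitem{RY} D. Revuz, M. Yor. {\em Continuous martingales and Brownian motion.} Third edition, Springer, Berlin, 1999.

\bibitem{Se} T. I. Seidman. How violent are fast controls? {\em Math. Control Signals Systems} {\bf 1} (1988), 89--95.

\bibitem{Sh} A. V. Shaposhnikov. Some remarks on Davie's uniqueness theorem. {\em Proc. Edinb. Math. Soc.} {\bf 59} (2016), 1019--1035.

\bibitem{Ts} B. S. Tsirelson. An example of a stochastic differential equation having no strong solution. {\em Theory Probab. Appl.} {\bf 20} (1975), 416--418.

\bibitem{Ve80} A. Yu. Veretennikov. On strong solutions and explicit formulas for solutions of stochastic integral equations. {\em Mat. Sb.} {\bf 111} (1980), 434--452.

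\bibitem{Ve83} A. Yu. Veretennikov. Stochastic equations with diffusion that degenerates with respect to part of the variables. {\em Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 47} (1983).

\bibitem{WZ} F.-Y. Wang, X. Zhang. Degenerate SDE with H\"older--Dini drift and non-Lipschitz noise coefficient. {\em SIAM J. Math. Anal.} {\bf 48} (2016), 2189--2226.

\bibitem{Zh} X. Zhang. Stochastic Hamiltonian flows with singular coefficients. {\em Sci. China Math.} {\bf 61} (2018), 1353--1384.

\bibitem{Zv} A. K. Zvonkin. A transformation of the phase space of a diffusion process that removes the drift. {\em Mat. Sb.} {\bf 93} (1974), 129--149.

\end{thebibliography}
\end{document}
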